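\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\I}{\mathcal I}
\newcommand{\B}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\title{Particle approximation of the Vlasov equation\\ in the presence of large-angle collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.} We derive the Vlasov equation from Newton's equations with the repulsive force $x/|x|^{\alpha+1}$, without cut-off or noise, for exponents above $(d+1)/2$. At this threshold the number of large-angle collisions starts to diverge with $N$, and the existing methods stop. The threshold is passed in every dimension $d\geq30$. As $d\to\infty$ we reach $\alpha=(1-o(1))\,d$, which is asymptotically the whole range below the Coulomb exponent, with the optimal Wasserstein rate. The initial data are independent, except that a vanishing fraction of the particles is discarded when $\alpha\geq d/2+1$. The main tool is a bound on the number of encounters in a small group of particles which depends neither on $d$ nor on $\alpha$. The Coulomb force and the low dimensions are not reached.

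\section{Introduction}

This paper is about the passage from Newton's equations to the Vlasov equation when the interaction is singular. The most important case, the Coulomb force in dimension three, is open and we do not settle it. That case combines two difficulties: some particles collide at a large angle, and the gradient of the force is not locally integrable. We overcome the first one, in high dimension.

The particles move in $\R^d$ according to
\begin{equation}\label{ODE}
\dot X_i=V_i,\qquad \dot V_i=\frac1N\sum_{j\neq i}K(X_i-X_j),\qquad K(x)=\frac{x}{|x|^{\alpha+1}}.
\end{equation}
The force is repulsive, so the solution is global as soon as the initial positions are distinct. The expected limit is
\begin{equation}\label{vlasov}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K\star\rho,\qquad \rho=\int f\,dv .
\end{equation}
The Coulomb exponent is $\alpha=d-1$. Hauray and Jabin \cite{HJ07} justified the limit for $\alpha<1$ and asked what happens for larger exponents. The range $\alpha<d/2$ is now covered by \cite{BDJ}, so we assume throughout that
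\[
d\geq6,\qquad d/2\leq\alpha<d-1,
\]
and we write $s=\alpha-1\geq2$ for the exponent of the potential.

\subsection{The relevant scales}

Two particles have a potential energy of order one when their distance is of order
\begin{equation}\label{defep}
\ep=N^{-1/s}.
\end{equation}
A pair which comes that close is deflected by an angle of order one. In unit time one expects $N^2\ep^{d-1}$ such collisions, and this number diverges exactly when $\alpha>(d+1)/2$.

We fix a probability density $f^0$, and a solution $f$ of \eqref{vlasov} on $[0,T]$ with $f(0)=f^0$ which is bounded and compactly supported. Such a solution exists for some $T>0$ whenever $f^0$ is bounded and compactly supported. Since $\alpha+1<d$, the field $E$ is bounded and Lipschitz in $x$. We measure time by the dimensionless number
\[
\tau=T\sqrt L,\qquad L=\sup_{t\leq T}\|\nabla E(t)\|_\infty .
\]

Let $Z_i^0=(X_i^0,V_i^0)$, $1\leq i\leq N$, be independent with law $f^0$, and let
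\[
\I=\{i\;:\ |X_i^0-X_j^0|\geq\ep\ \text{ for all }j\neq i\}.
\]
We solve \eqref{ODE} for the particles of $\I$, the sum being taken over $j\in\I$. If $\alpha<d/2+1$, then $\I=\{1,\dots,N\}$ with probability at least $1-CN^{2-d/s}\to1$, and the data are simply independent. For larger $\alpha$ we are discarding the few particles which start with a large potential energy.

We write $Z_i=(X_i,V_i)$ for the solution and $\mu_N=|\I|^{-1}\sum_{i\in\I}\delta_{Z_i}$ for its empirical measure. The characteristic of \eqref{vlasov} issued from $Z_i^0$ is denoted by $\hat Z_i=(\hat X_i,\hat V_i)$.

\subsection{Main results}

Our first theorem goes far above the threshold.

\begin{theorem}\label{main}
There is an absolute constant $C_0$ with the following property. Assume that for some integer $k\geq2$
\begin{equation}\label{range}
\frac d2\leq\alpha\leq\frac{k}{k+1}\,d-(C_0k)^{5k}(1+\tau),
\end{equation}
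and set $\gamma=1/d$. Then there is $C$, independent of $N$, such that with probability at least $1-CN^{-\gamma}$:
\begin{enumerate}
\item[(i)] $N-|\I|\leq N^{1-1/k}$, and $|Z_i(t)|\leq C$ for all $i\in\I$ and $t\leq T$;
\item[(ii)] $\sup_{t\leq T}|Z_i(t)-\hat Z_i(t)|\leq CN^{-\gamma}$ for all $i\in\I$, with at most $CN^{1-1/k}$ exceptions;
\item[(iii)] $\sup_{t\leq T}W_1(\mu_N(t),f(t))\leq C\,(N^{-\gamma}+N^{-1/(2d)})$.
\end{enumerate}
\end{theorem}

{\bf Remark.} The resulting rate $N^{-1/(2d)}$ in the Wasserstein distance $W_1$ is optimal: a measure with $N$ atoms cannot be closer to a bounded density on $\R^{2d}$. Taking $k=\lfloor\log d/(25\log\log d)\rfloor$, we see that for $d$ large the theorem applies whenever
\[
\frac d2\leq\alpha\leq\Bigl(1-30\,\frac{\log\log d}{\log d}\Bigr)\,d\quad\text{and}\quad\tau\leq\sqrt d .
\]

The constant in \eqref{range} is very large. When collisions only involve pairs, we obtain an explicit range.

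\begin{theorem}\label{binary}
Assume that $\tau<\pi$, that $\alpha\geq d/2$, and that
\begin{equation}\label{range2}
\frac{3(\alpha+1)}{2(d-1)}+\frac2{\alpha-1}<1 .
\end{equation}
Then the conclusions of Theorem \ref{main} hold with $k=2$ and some $\gamma>0$.
\end{theorem}

Condition \eqref{range2} allows $\alpha>(d+1)/2$ as soon as $d\geq30$, and it extends up to $2d/3-O(1)$. The exceptions in (ii) cannot be avoided, because large-angle collisions do take place.

\begin{theorem}\label{deflect}
In the setting of Theorem \ref{binary}, assume that $\alpha>(d+1)/2$ and that $f^0$ is continuous. There is $c>0$ such that, with probability tending to one, at least $c\,N^{2-\frac{d-1}{\alpha-1}}(\log N)^{1-d}$ particles satisfy $\sup_{t\leq T}|V_i-\hat V_i|\geq c$.
\end{theorem}

These results have three limitations: the dimension must be large, the time is bounded in terms of $d$, and some particles are discarded when $\alpha\geq d/2+1$. The first is the essential one, and its origin is explained below.

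For Lipschitz forces the limit is due to Braun and Hepp \cite{BH} and Dobrushin \cite{Do}. Singular forces with $\alpha<1$ were treated in \cite{HJ07,HJ15}, and Grass \cite{Gr} went up to $\alpha=4/3$ in dimension three. The duality method of Bresch, Duerinckx and Jabin \cite{BDJ} covers $K\in L^2_{\rm loc}$. Duerinckx and Jabin \cite{DJ} extended it to $\alpha<d/2+\gamma_*$, where $\gamma_*=1/5+O(1/d)$, which includes the Coulomb force in the plane. Nam and Nguyen \cite{NN} reached $\alpha<(d+1)/2$ in the presence of a vanishing noise. This last exponent is the natural limit of the $L^2$ methods, since velocity averaging gains at most half a derivative; see the discussion in \cite{DJ}. More singular forces have been handled with a cut-off \cite{HJ15,LP,FP}, with a fixed noise \cite{FW}, or for monokinetic data \cite{Se}. To our knowledge, the theorems above are the first for the system \eqref{ODE} with genuinely kinetic data and $\alpha\geq(d+1)/2$.

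We compare \eqref{ODE} with a truncated system, in which close particles interact through the true force and all others are replaced by the field $E$. In that system each particle is influenced by a bounded number of others. The error on the force is a power $N^{-c}$, where $c$ depends essentially only on $\alpha/d$. A collision amplifies this error by $1/\ep$, which in high dimension is a very small power of $N$. We may therefore afford many collisions, provided their number is bounded independently of $d$ and $\alpha$. This has to include multiple collisions and recollisions, and it is the content of Lemma \ref{group}. In low dimension the amplification exceeds the gain and the argument fails.

Several ingredients are borrowed. The comparison with independent characteristics, the particles being sorted according to their encounters, comes from \cite{LP,Gr}. Bounding the volume of backward clusters with Liouville's theorem is the idea of Lanford \cite{La} and King \cite{Ki}; see also \cite{APST}. Lemma \ref{group} relies on the classical pseudo-conformal identity, and its induction on subgroups is modelled on the bounds for the number of collisions of finitely many particles in \cite{Va,Il}.

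In what follows $C$ and $c$ are positive constants independent of $N$, and $N$ is large. Section 2 is deterministic and concerns a fixed number of particles. Section 3 controls the truncated system. We prove the stability estimate in Section 4, deduce Theorems \ref{main} and \ref{binary} in Section 5, and prove Theorem \ref{deflect} in Section 6.

\section{Dispersion of a small group of particles}

For a function $a\geq0$ and an interval $J$ we set
\[
[a]_J=\int_Ja(t)\,\dist(t,\partial J)\,dt .
\]
This quantity decreases when $J$ is replaced by a subinterval. If $a$ is the size of the gradient of the force, a bound on $[a]_J$ means that violent encounters occur only near the ends of $J$.

\subsection{Estimate on the number of encounters}

\begin{lemma}\label{group}
Let $\eta_k=2^{-k}/400$. There is a nondecreasing sequence of integers $n_k\leq(C_1k)^{4k}$, with $C_1$ absolute, for which the following holds. Let $\mu>0$ and let $x_1,\dots,x_k$ be distinct points which satisfy, on a compact interval $I$,
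\[
\ddot x_i=\mu\sum_{j\neq i}K(x_i-x_j)+F_i,\qquad |F_i-F_j|\leq b(t)\,|x_i-x_j|,
\]
with $b$ bounded and $[b]_I\leq\eta_k$. Then $I$ can be cut into at most $n_k$ intervals $J$ on which
\[
[a]_J\leq C(k,\alpha),\qquad\text{where}\quad a=\mu\sum_{i<j}|x_i-x_j|^{-\alpha-1}.
\]
\end{lemma}

\begin{proof}
We argue by induction, starting from $n_1=1$. In this proof constants may depend on $k$ and $\alpha$, but the number of intervals may only depend on $k$. Write $\eta=\eta_k$, so that $\eta\leq1/(288k^2)$. Cutting $I$ at its midpoint and reversing time on the second half, we may assume that
\begin{equation}\label{hardy}
I=[0,T_0],\qquad\int_0^{T_0}t\,b(t)\,dt\leq\eta .
\end{equation}
Let $X\in\R^{dk}$ be the vector of the positions relative to the centre of mass, and
\[
R=|X|,\qquad U=\frac\mu s\sum_{i<j}|x_i-x_j|^{-s},\qquad e=(|\dot X|^2+2U)^{1/2}.
\]
Then $\ddot X=-\nabla U(X)+F$ with $|F|\leq bR$. Consequently $|\dot e|\leq bR$.

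Given a time $t_0$, let $\sigma=t-t_0$ and $P^2=|X-\sigma\dot X|^2+2\sigma^2U$. Since $X\cdot\nabla U=-sU$,
\[
\frac d{dt}P^2=2(2-s)\,\sigma U-2\sigma\,(X-\sigma\dot X)\cdot F .
\]
As $s\geq2$, the first term makes $P$ decrease when $|\sigma|$ increases. Moreover $P^2=R^2-2\sigma X\cdot\dot X+\sigma^2e^2$. Hence
\begin{equation}\label{conformal}
\bigl|R-|\sigma|e\bigr|\leq P\leq R(t_0)+\Bigl|\int_{t_0}^t|u-t_0|\,b\,R\,du\Bigr| .
\end{equation}

{\em Step 1: The initial phase.} Let $t_1>0$ be the largest time in $I$ such that $4te\leq R$ on $[0,t_1]$. Set $R_1=R(t_1)$ and $e_*=R_1/(4t_1)$. Then $e(t_1)\leq e_*$, with equality if $t_1<T_0$. For $t\leq t_1$ we have $e(t)\leq e_*+\int_t^{t_1}bR$, so \eqref{hardy} gives $\int_0^{t_1}e\leq R_1/4+\eta\max_{[0,t_1]}R$. Since $|\dot R|\leq e$, it follows that
\begin{equation}\label{frozen}
\int_0^{t_1}e\,dt\leq R_1/2,\qquad R_1/2\leq R\leq3R_1/2\quad\text{on }[0,t_1].
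\end{equation}

{\em Step 2: The main phase.} Assume $t_1<T_0$ and let $t\geq t_1$. As long as $e\leq2e_*$, we have $R\leq4e_*t$, and so $\int_{t_1}^tbR\leq4\eta e_*$. By continuity
\begin{equation}\label{energy}
e_*/2\leq e\leq2e_*\quad\text{on }[t_1,T_0],\qquad\int_{t_1}^{T_0}bR\,dt\leq4\eta e_* .
\end{equation}
Choose for $t_0$ a point where $R$ is minimal on $[t_1,T_0]$, and let $R_0=R(t_0)$. By \eqref{conformal}, $P\leq R_0+4\eta e_*|\sigma|$ and $R\geq e_*|\sigma|/4-R_0$. Since also $R\geq R_0$, we obtain
\begin{equation}\label{size}
r/9\leq R\leq2r\quad\text{on }[t_1,T_0],\qquad\text{where}\quad r=R_0+e_*|\sigma| .
\end{equation}
The derivative of $X/\sigma$ has norm at most $P/\sigma^2$. Let $\sigma_1=72k^2R_0/e_*$. Using \eqref{conformal} and Fubini's theorem, we see that on each of the two intervals $\{\pm\sigma\geq\sigma_1\}$ of the main phase, $X/\sigma$ differs from its value at $\pm\sigma_1$ by at most
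\begin{equation}\label{hubble}
\frac{R_0}{\sigma_1}+\int_{t_1}^{T_0}bR\,dt\leq\frac1{4k^2}\cdot\frac{e_*}9 .
\end{equation}
By \eqref{size}, that value has norm at least $e_*/9$.

{\em Step 3: Splitting into two subgroups.} The diameter of the configuration $X$ is at least $|X|/\sqrt k$. Its points can therefore be split into two nonempty subgroups at distance at least $|X|/k^2$ from each other. If $|X'-X|\leq|X|/(4k^2)$, the same subgroups are at distance at least $|X'|/(4k^2)$ in the configuration $X'$. The last property is invariant under dilations of $X'$.

It follows that $I$ can be cut into at most $C_2k^4$ intervals, $C_2$ absolute, on each of which two fixed subgroups stay at distance at least $R/(4k^2)$. Indeed, by \eqref{frozen}, $4k^2+1$ intervals suffice for the initial phase. For $|\sigma|\leq\sigma_1$ in the main phase, $X$ travels a distance at most $288k^2R_0$ while $R\geq R_0$, so $1152k^4+2$ intervals suffice. By \eqref{hubble}, one splitting suffices on each of the two remaining intervals.

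We have $|K(y)-K(y')|\leq C|y-y'|\min(|y|,|y'|)^{-\alpha-1}$. On each of these intervals, each subgroup thus satisfies the equation of the lemma with $b$ replaced by $b+b'$, where $b'=C\mu R^{-\alpha-1}$.

{\em Step 4: The mutual force is weak, or the whole group is compressed.} Let $\kappa\in(0,1)$ and define $r_*$ by $\mu r_*^{-s}=\kappa e_*^2$. We claim that $I$ is the union of at most five intervals $J$, each of which satisfies
\[
\text{either}\quad[\mu R^{-\alpha-1}]_J\leq C\kappa,\qquad\text{or}\quad[a]_J\leq C_\kappa,
\]
where $C$ does not depend on $\kappa$.

The second alternative holds if $|J|\leq2r_*/e_*$ and $e\leq C_\kappa e_*$ on $J$. Indeed $U\leq e^2$ then forces all distances to be at least $c_\kappa r_*$, so that $a\leq C_\kappa e_*^2/r_*^2$.

In the main phase this applies to the interval $\{r\leq r_*\}$. On the two intervals $\{r\geq r_*,\ \pm\sigma\geq0\}$ we have $\dist(t,\partial J)\leq|\sigma|\leq r/e_*$, and \eqref{size} yields
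\[
[\mu R^{-\alpha-1}]_J\leq\frac{C\mu}{e_*^2}\int_{r_*}^\infty r^{-s-1}\,dr\leq C\kappa .
\]

In the initial phase, \eqref{frozen} gives for $0<u\leq1$
\[
[\mu R^{-\alpha-1}]_{[0,ut_1]}\leq Cu^2\,\mu R_1^{-s}/e_*^2 .
\]
If $R_1\geq r_*$, this is at most $C\kappa$ for $u=1$. If $R_1<r_*$, we take $u=\kappa$ and use $\mu R_1^{-s}\leq CU(t_1)\leq Ce_*^2$. The remaining interval $[\kappa t_1,t_1]$ then has length less than $r_*/e_*$, and $e\leq R/(4t)\leq2e_*/\kappa$ there. The claim is proved.

{\em Step 5: Conclusion.} Fix $\kappa$, depending on $k$ and $\alpha$, so small that the first alternative implies $[b']_J\leq\eta_k$. Take the common refinement of the partitions of Steps 3 and 4. There is nothing to prove on the intervals which satisfy the second alternative.

On the others $[b+b']_J\leq2\eta_k=\eta_{k-1}$, so the induction hypothesis applies to both subgroups. The common refinement of the two resulting partitions has at most $2n_{k-1}$ intervals. On each of them $[a]$ is bounded, because the pairs with one point in each subgroup contribute at most $C\mu R^{-\alpha-1}$ to $a$. Altogether we may take $n_k\leq C_3k^4n_{k-1}$ with $C_3$ absolute.
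\end{proof}

\subsection{The case of two particles}

\begin{lemma}\label{pair}
Let $r>0$ satisfy $\ddot r\geq\mu r^{-\alpha}-br$ on $[0,T]$, where $\mu,b>0$ are constants and $T\sqrt b<\pi$. Then $[0,T]$ can be cut into two intervals $J$ with $[\mu r^{-\alpha-1}]_J\leq C(\alpha,T\sqrt b)$.
\end{lemma}

\begin{proof}
Let $\phi=\cos(\sqrt b\,(t-T/2))$, so that $c\leq\phi\leq1$. Use the time $u=\int dt/\phi^2$ and the unknown $y=r/\phi$. Then
\begin{equation}\label{sturm}
\frac{d^2y}{du^2}=\phi^3\,(\ddot r+br),
\end{equation}
which is at least $\mu y^{-\alpha}$. Let $y_0=y(u_0)$ be the minimum of $y$ and let $\omega^2=\mu y_0^{-s}$. As long as $y\leq2y_0$, its second derivative is at least $c\,\omega^2/y_0$. By convexity, $y\geq c\,(y_0+\omega|u-u_0|)$ everywhere. Hence $\int\mu y^{-\alpha-1}|u-u_0|\,du\leq C$, and we cut at $u_0$.
\end{proof}

\subsection{Estimate on the growth of errors}

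\begin{lemma}\label{growth}
Let $J=[p,q]\subset[0,T]$ and $\ep\leq1$. Let $\xi$ be a function with values in a finite-dimensional normed space such that
\[
|\ddot\xi|\leq a|\xi|+G\ \text{ on }J,\qquad[a]_J\leq A,\qquad0\leq a\leq A\ep^{-2},
\]
where $G$ is a constant. Then $\NN=|\xi|/\ep+|\dot\xi|$ satisfies
\[
\sup_J\NN\leq C(A,T)\,\ep^{-1}\,(\NN(p)+G).
\]
\end{lemma}

\begin{proof}
Let $w=\ep+\dist(\cdot,\partial J)$. Considering separately the points within $\ep$ of $\partial J$, we find $\int_Jaw\leq C$. Set $\Theta=\NN(p)+G$.

On the first half of $J$, let $\psi(t)=\max(|\xi(p)|/\ep,\ \sup_{[p,t]}|\dot\xi|)$. Then $|\xi|\leq w\psi$, so $\psi(t)\leq C\Theta+\int_p^taw\psi$. Gronwall's lemma gives $|\xi|+|\dot\xi|\leq C\Theta$ there.

On the second half, Taylor's formula from the midpoint $m$ gives $|\xi(t)|\leq C\Theta+\int_m^taw|\xi|$, since $t-u\leq w(u)$ for $m\leq u\leq t$. So again $|\xi|\leq C\Theta$. Finally $|\dot\xi|\leq C\Theta(1+\int_Ja)\leq C\Theta/\ep$.
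\end{proof}

\section{Control of the truncated dynamics}

We fix integers $k\geq2$ and $\nu\geq1$ and a number $\gamma>0$ such that
\begin{equation}\label{cond}
\Bigl(1+\frac1k+\gamma\Bigr)\frac{\alpha+1}{d-1}+\frac\nu s+\gamma\leq1,\qquad
\frac\nu s+2\gamma\leq\frac1k\Bigl(1-\frac{\alpha+1}d\Bigr).
\end{equation}
The integer $k$ will bound the size of the clusters, and $\nu$ the number of uses of Lemma \ref{growth}. Define the truncation length $\ell$ and three small parameters by
\[
\theta=N\ell^{d-1}=N^{-1/k-\gamma},\qquad\lambda=\frac1{N\ell^{\alpha+1}},\qquad\delta=N^{-\gamma}\ep^\nu .
\]
The two inequalities \eqref{cond} say that
\begin{equation}\label{cond'}
\lambda\leq\delta,\qquad N^\gamma\,N^{-\frac1k(1-\frac{\alpha+1}d)}\leq\delta .
\end{equation}
They also imply $\ep\ll\ell$ and $\gamma\leq1/(2k)$.

Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Write
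\[
K_1=\chi(|x|/\ell)\,K,\qquad K_2=K-K_1,\qquad g(x)=(|x|+\ell)^{-\alpha-1}.
\]
Then $|K_2|\leq C(|x|+\ell)^{-\alpha}$ and $|\nabla K_2|\leq Cg$. Moreover $K_1=-\nabla\Phi$, where
\begin{equation}\label{pot}
\Phi\geq0,\qquad|x|^{-s}-(\ell/2)^{-s}\leq s\,\Phi(x)\leq|x|^{-s}.
\end{equation}
The truncated dynamics of a set $A$ of particles is
\begin{equation}\label{trunc}
\dot{\bar X}_i=\bar V_i,\qquad\dot{\bar V}_i=E(t,\bar X_i)+\frac1N\sum_{j\in A,\ j\neq i}K_1(\bar X_i-\bar X_j),\qquad i\in A .
\end{equation}
Its flow is global and preserves Lebesgue measure on the configurations with distinct positions. We reserve the notation $\bar Z_i=(\bar X_i,\bar V_i)$ for the solution with $A=\I$ and initial data $Z_i^0$.

Let $R^0$ bound $|x|$ and $|v|$ on the support of $f^0$, and set
\[
V_*=\sqrt{k(R^0)^2+k^2}+\sqrt k\,T\|E\|_\infty,\qquad R_*=R^0+(1+T)V_* .
\]
We use the times $t_n=nT/M$, $0\leq n\leq M$, with $M=\lceil4R_*T/\ell\rceil$. A particle with speed at most $R_*$ moves by at most $\ell/4$ in one step.

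\subsection{Estimate on the histories}

A {\em history} ending at step $n$ is a sequence $A_0\supset A_1\supset\dots\supset A_n$ of nonempty subsets of $\{1,\dots,N\}$. Its motion starts from the points $Z_i^0$, $i\in A_0$. During $[t_p,t_{p+1}]$ the particles of $A_p$ follow the truncated dynamics of $A_p$, and those of $A_p\setminus A_{p+1}$ are dropped at time $t_{p+1}$.

The history is {\em realized} if positions and velocities remain bounded by $R_*$ along this motion, and if each dropped particle is, at the time $t_{p+1}$ when it is dropped, within $2k\ell$ of a particle of $A_{p+1}$.

\begin{lemma}\label{hist}
Let $q\geq m\geq1$, $n\leq M$ and $D\subset(\R^d)^m$. Consider the realized histories ending at step $n$ with $|A_0|=q$ and $|A_n|=m$, for which the positions of $A_n$ at time $t_n$, ordered by label, lie in $D$. Their expected number is at most $C_q\,N^m\,|D|\,\theta^{q-m}$.
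\end{lemma}

\begin{proof}
Fix the history. Record the state of each dropped particle at the time when it is dropped, and the state of $A_n$ at time $t_n$. The map from the initial data of $A_0$ to these records is a composition of flows \eqref{trunc}, so it preserves Lebesgue measure.

By solving backward, we see that the state of $A_{p+1}$ at time $t_{p+1}$ is a function of the records of the particles of $A_{p+1}$ alone. We may therefore integrate the records in the order in which the particles are dropped. Each dropped particle gives a factor $C\ell^d$, and the last integration gives $C|D|$. The probability of our event is thus at most $C\|f^0\|_\infty^q\,\ell^{d(q-m)}|D|$. There are at most $N^m(NM)^{q-m}$ histories, and $NM\ell^d\leq C\theta$.
\end{proof}

Call a realized history {\em compact} if $|A_0|\leq2k$, $|A_n|\geq2$, and the final positions of $A_n$ have diameter at most $4k\ell$. Let $m_0=\lceil4/\gamma\rceil$.

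\begin{lemma}\label{event}
The following properties hold on an event $\Omega_N$ of probability at least $1-CN^{-\gamma}$.
\begin{enumerate}
\item[(a)] No compact history has $|A_0|>k$. There are at most $N^{1-1/k}$ compact histories, and $N-|\I|\leq N^{1-1/k}$.
\item[(b)] Let $n\leq M$, let $r=2^j\ell\in[\ell,1]$, and let $Q$ be a cube of the grid of mesh $r$. At most $N^4(Nr^d)^{m_0}$ realized histories ending at step $n$ have $|A_n|=m_0$, $|A_0|\leq km_0$, and all final positions in $Q$. The same bound holds for the number of sets of $m_0$ points $\hat X_j(t_n)$ contained in $Q$.
\item[(c)] For all $t\leq T$ and $|x|\leq R_*$,
\[
\frac1N\sum_{j=1}^Ng(x-\hat X_j(t))\leq C,\qquad\Bigl|\frac1N\sum_{j=1}^NK_2(x-\hat X_j(t))-E(t,x)\Bigr|\leq C\lambda .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{hist}, the expected number of compact histories with $|A_0|=q$ is at most
\[
CM\sum_{m=2}^qN^m\ell^{d(m-1)}\theta^{q-m}\leq CN\theta^{q-1}.
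\]
Also ${\mathbb E}(N-|\I|)\leq CN^2\ep^d\leq CN\theta$. Since $N\theta^k=N^{-k\gamma}$ and $N\theta=N^{1-1/k-\gamma}$, Markov's inequality gives (a).

Both numbers in (b) have expectation at most $C(Nr^d)^{m_0}$, by Lemma \ref{hist} and because $\rho$ is bounded. Only $C\ell^{-d-1}\leq CN^3$ triples $(n,r,Q)$ matter, so (b) fails with probability at most $C/N$.

For (c), recall that the $\hat X_j(t)$ are independent with density $\rho(t)$. The terms $g/N$ are bounded by $\lambda$, and the mean of their sum is bounded since $\alpha+1<d$. The terms $K_2/N$ are bounded by $C\lambda\ell$. As $2\alpha\geq d$, the variance of their sum is at most
\[
\frac CN\int(|y|+\ell)^{-2\alpha-1}dy\leq\frac CN\,\ell^{d-2\alpha-1}=C\theta\ell^2\lambda^2 .
\]
The mean of this sum differs from $E$ by $|K_1\star\rho|\leq C\ell^{d-\alpha}\leq C\lambda$. By Bernstein's inequality, (c) fails at a given $(t,x)$ with probability at most $\exp(-N^c)$. All the functions involved are Lipschitz in $(t,x)$ with constants polynomial in $N$, so a union bound over a polynomial net concludes.
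\end{proof}

\subsection{Estimate on the size of the clusters}

From now on we work on $\Omega_N$. For $p<M$, let $G_p$ be the graph on $\I$ which joins $i$ and $j$ when $|\bar X_i(t_p)-\bar X_j(t_p)|\leq2\ell$.

The {\em past} of a set $A\subset\I$ at step $n$ is the history defined as follows: $A_n=A$, and $A_p$ is the union of the components of $G_p$ which meet $A_{p+1}$. We write $\Pi_n(A)=A_0$. Note that $\Pi_n(A\cup A')=\Pi_n(A)\cup\Pi_n(A')$.

\begin{lemma}\label{cluster}
We have $|\Pi_n(\{i\})|\leq k$ for all $i\in\I$ and $n\leq M$. On $[0,T]$,
\[
|\bar X_i|,\ |\bar V_i|\leq R_*,\qquad|\bar X_i-\bar X_j|\geq c_1\ep\quad(i\neq j),
\]
where $0<c_1\leq1$ is independent of $N$. During $[t_p,t_{p+1}]$, distinct components of $G_p$ stay at distance at least $3\ell/2$. Every past is a realized history, whose motion is that of the $\bar Z_i$.
\end{lemma}

\begin{proof}
Assume the statement up to time $t_n$; it is clear for $n=0$. Let $S$ be a component of $G_n$, and suppose that $|\Pi_n(S)|>k$. List the elements of $S$ in such a way that every initial segment is connected. Let $A$ be the first segment with $|\Pi_n(A)|>k$. One particle adds at most $k$ elements to the past, so $|A|\geq2$ and $|\Pi_n(A)|\leq2k$. The past of $A$ is then a compact history, which contradicts (a). Hence $\Pi_{n+1}(\{i\})=\Pi_n(S)$ has at most $k$ elements for every $i\in S$.

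Now let each component $S$ evolve alone during $[t_n,t_{n+1}]$. Along its past, followed by this last step, consider the energy of the particles which have not been dropped,
\[
{\mathcal E}=\sum_i|v_i|^2+\frac2N\sum_{i<j}\Phi(x_i-x_j).
\]
Initially ${\mathcal E}\leq k(R^0)^2+k^2$, by \eqref{pot} and the definition of $\I$. Dropping particles decreases $\mathcal E$. In between, $\sqrt{\mathcal E}$ grows at a rate at most $\sqrt k\,\|E\|_\infty$. So ${\mathcal E}\leq V_*^2$. This bounds velocities and positions by $R_*$ and, by \eqref{pot}, bounds the distances within $S$ from below by $c_1\ep$.

Distinct components therefore stay at distance at least $2\ell-\ell/2$ and do not interact. By uniqueness, their separate motions coincide with the $\bar Z_i$. Finally a component has diameter at most $2k\ell$ at time $t_{n+1}$, so all the pasts at step $n+1$ are realized.
\end{proof}

\subsection{Estimate on the force}

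Let $\B$ be the set of the particles which have a neighbour in some $G_p$. The past of a component with at least two elements is a compact history, so (a) gives
\begin{equation}\label{bad}
|\B|\leq kN^{1-1/k},\qquad\text{and}\qquad\bar Z_i=\hat Z_i\quad\text{for }i\in\I\setminus\B .
\end{equation}

\begin{lemma}\label{force}
For all $t\leq T$ and $|x|\leq R_*$,
\begin{gather*}
\frac1N\sum_{j\in\I}g(x-\bar X_j)\leq C,\qquad\frac1N\sum_{j\in\B}g(x-\bar X_j)\leq C\delta,\\
\Bigl|\frac1N\sum_{j\in\I}K_2(x-\bar X_j)-E(t,x)\Bigr|\leq C\delta .
\end{gather*}
\end{lemma}

\begin{proof}
Suppose that a cube $Q$ as in (b) contains $n_Q$ points $\bar X_j(t_n)$. Each subset of $m_0$ of them has a realized past with $|A_0|\leq km_0$. Hence $\binom{n_Q}{m_0}\leq N^4(Nr^d)^{m_0}$, which gives $n_Q\leq C(1+N^{1+\gamma}r^d)$. Particles move by less than $\ell$ in one step, so the same bound holds at all times for every ball of radius $r\geq\ell$. It also holds for the points $\hat X_j$.

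Summing over dyadic radii $r\geq\ell$ and using \eqref{bad} and \eqref{cond'}, we get
\begin{align*}
\frac1N\sum_{j\in\B}g(x-\bar X_j)&\leq C\sum_rr^{-\alpha-1}\min\Bigl(N^{-1/k},\ \frac1N+N^\gamma r^d\Bigr)\\
&\leq C\Bigl(\lambda+N^\gamma N^{-\frac1k(1-\frac{\alpha+1}d)}\Bigr)\leq C\delta .
\end{align*}
In the same way, the sum of $g(x-\hat X_j)/N$ over the indices $j$ which are in $\B$ or outside $\I$ is at most $C\delta$. For all other indices $\bar X_j=\hat X_j$. Since $|K_2|\leq Cg$ on bounded sets, the two remaining bounds follow from (c).
\end{proof}

\section{Stability of the truncated dynamics}

Let $m_\tau=\lceil10\cdot2^{k/2}(1+\tau)\rceil$.

\begin{prop}\label{stab}
Assume \eqref{cond}, and that
\[
\text{either}\quad\nu=(m_\tau+k)\,n_k,\qquad\text{or}\quad k=\nu=2\ \text{ and }\ \tau<\pi .
\]
Then on $\Omega_N$, for all $i\in\I$ and $t\leq T$,
\[
|X_i-\bar X_i|\leq CN^{-\gamma}\ep,\qquad|V_i-\bar V_i|\leq CN^{-\gamma}.
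\]
\end{prop}

\begin{proof}
Let $\xi_i=X_i-\bar X_i$, so that $\xi_i(0)=\dot\xi_i(0)=0$. We work on the maximal interval where $\max_i|\xi_i|\leq c_1\ep/4$. Set
\[
G(t)=\delta+\sup_{u\leq t}\Bigl(\max_{j\in\I\setminus\B}|\xi_j(u)|+\delta\max_{j\in\B}|\xi_j(u)|\Bigr).
\]

{\em Step 1: The equation for the error.} Subtracting \eqref{trunc} from \eqref{ODE},
\begin{align*}
\ddot\xi_i={}&\frac1N\sum_{j\neq i}\bigl(K_1(X_i-X_j)-K_1(\bar X_i-\bar X_j)\bigr)\\
&+\frac1N\sum_{j\neq i}\bigl(K_2(X_i-X_j)-K_2(\bar X_i-\bar X_j)\bigr)\\
&+\frac1N\sum_{j\in\I}K_2(\bar X_i-\bar X_j)-E(t,\bar X_i).
\end{align*}
We use Lemma \ref{cluster}. During $[t_p,t_{p+1}]$, the first sum only involves the component of $i$ in $G_p$, and its terms are bounded by $C|\bar X_i-\bar X_j|^{-\alpha-1}(|\xi_i|+|\xi_j|)$. The terms of the second sum are bounded by $Cg(\bar X_i-\bar X_j)(|\xi_i|+|\xi_j|)$.

Let $A$ be a union of components of $G_p$, and equip $\xi_A=(\xi_i)_{i\in A}$ with the maximum norm. Lemma \ref{force} gives, during $[t_p,t_{p+1}]$,
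\begin{equation}\label{error}
|\ddot\xi_A|\leq C(1+a_A)|\xi_A|+CG,\qquad a_A=\frac1N\sum_{i<j\in A}|\bar X_i-\bar X_j|^{-\alpha-1}.
\end{equation}
If $|A|\leq k$, then $a_A\leq C\ep^{-2}$ by Lemma \ref{cluster} and \eqref{defep}. For $i\notin\B$ we may take $A=\{i\}$, and we obtain
\begin{equation}\label{good}
|\xi_i(t)|+|\dot\xi_i(t)|\leq C\int_0^tG(u)\,du .
\end{equation}

{\em Step 2: The particles of $\B$.} Let $i\in\B$ and $t\in[t_n,t_{n+1}]$, and consider the past of $\{i\}$ at step $n+1$. It cuts $[0,t]$ into at most $k$ intervals on which the set $A=A_p$ is constant. On each of them
\[
\ddot{\bar X}_j=\frac1N\sum_{l\in A,\ l\neq j}K(\bar X_j-\bar X_l)+F(t,\bar X_j),\qquad j\in A,
\]
where $F(t,x)=E(t,x)-\frac1N\sum_{l\in A}K_2(x-\bar X_l)$. This field is Lipschitz in $x$ with constant $b=L+Ck\lambda=L+o(1)$.

In the first case of the proposition, also cut $[0,T]$ into $m_\tau$ equal parts. Each part $I$ has $[b]_I\leq(1+\tau^2)/(4m_\tau^2)\leq\eta_k$. We now have at most $m_\tau+k$ intervals, and we apply Lemma \ref{group} to each. This cuts $[0,t]$ into at most $\nu$ intervals $J$ on which $A$ is constant and $[a_A]_J\leq C$.

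In the second case, Lemma \ref{cluster} shows that each particle has at most one neighbour over the whole time interval. If $j$ is the neighbour of $i$, we may thus take $A=\{i,j\}$ throughout. The distance $r=|\bar X_i-\bar X_j|$ satisfies $\ddot r\geq2r^{-\alpha}/N-br$, with a fixed $b>L$ such that $T\sqrt b<\pi$. Lemma \ref{pair} gives the same conclusion with $\nu=2$.

We apply Lemma \ref{growth} to \eqref{error} on these intervals one after the other, with $G$ bounded by $G(t)$. Dropping particles only decreases the norms, so
\begin{equation}\label{ampl}
|\xi_i(t)|/\ep+|\dot\xi_i(t)|\leq C\ep^{-\nu}G(t).
\end{equation}

{\em Step 3: Conclusion.} Recall that $\delta\ep^{-\nu}=N^{-\gamma}$. By \eqref{good} and \eqref{ampl},
\[
G(t)\leq\delta+C\int_0^tG(u)\,du+CN^{-\gamma}G(t).
\]
The last term is absorbed for $N$ large, and Gronwall's lemma gives $G\leq C\delta$. Inserting this in \eqref{good} and \eqref{ampl}, we obtain the bounds of the proposition. In particular $\max_i|\xi_i|\ll\ep$, so the maximal interval is $[0,T]$.
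\end{proof}

\section{Convergence of the density}

\subsection{Choice of the parameters}

For Theorem \ref{main}, take $\gamma=1/d$ and $\nu=(m_\tau+k)n_k$, and let $\Gamma=(C_0k)^{5k}(1+\tau)$. By Lemma \ref{group} we may choose $C_0$ so that $\Gamma\geq k^2(3\nu+4)$. From \eqref{range} we have $d\geq2\Gamma$, $s\geq d/3$, and
\[
\Bigl(1+\frac1k+\frac1d\Bigr)\frac{\alpha+1}{d-1}\leq\frac{d-\Gamma+2}{d-1}\leq1-\frac{\Gamma-3}d\leq1-\frac{3\nu+1}d .
\]
This gives the first inequality of \eqref{cond}. The second follows from
\[
\frac1k\Bigl(1-\frac{\alpha+1}d\Bigr)\geq\frac1{k(k+1)}\geq\frac{3\nu+2}d .
\]

For Theorem \ref{binary}, take $k=\nu=2$. With $\gamma=0$, the first inequality of \eqref{cond} is strict by \eqref{range2}. So is the second: $x=(\alpha+1)/d$ exceeds $1/2$, hence $2/s<1-3x/2\leq(1-x)/2$. Both therefore hold for some $\gamma>0$.

\subsection{Proof of Theorems \ref{main} and \ref{binary}}

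On $\Omega_N$, properties (i) and (ii) follow from Proposition \ref{stab}, Lemma \ref{event}(a), Lemma \ref{cluster} and \eqref{bad}.

Let $\hat\mu_N=N^{-1}\sum_{i=1}^N\delta_{\hat Z_i}$. Since $\gamma\leq1/k$, (i) and (ii) give $W_1(\mu_N(t),\hat\mu_N(t))\leq CN^{-\gamma}$. The characteristic flow is Lipschitz and transports $f^0$ to $f(t)$, so
\[
W_1(\hat\mu_N(t),f(t))\leq C\,W_1(\hat\mu_N(0),f^0).
\]
For an independent sample of a compactly supported law on $\R^{2d}$, with $2d>2$, the last distance has expectation at most $CN^{-1/(2d)}$; see \cite[Theorem 1]{FG}. Changing one point changes it by at most $C/N$. By the bounded differences inequality it is at most $CN^{-1/(2d)}$, outside an event of probability $\exp(-cN^{1-1/d})$. This proves (iii). \qed

\medskip

Propagation of chaos follows as well. By exchangeability, a given particle is discarded or exceptional with probability at most $CN^{-\gamma}$. Hence, for every fixed $p$, the trajectories $(Z_1,\dots,Z_p)$ converge in law to $p$ independent characteristics.

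\section{Proof of Theorem \ref{deflect}}

{\em Step 1: Frontal pairs.} Let $r=\ep/\log N$. Since $f$ is continuous, it is bounded below on a set $I_0\times B_0\times(B_1\cup B_2)$. Here $I_0\subset(0,T)$ is a compact interval and $B_0,B_1,B_2$ are balls, the last two being at a distance $v_0>0$.

For a pair $\{i,j\}$ let $y=\hat X_i-\hat X_j$. Call the pair {\em frontal} if $|y(t_*)|\leq r$ and $|\dot y(t_*)|\geq v_0$ for some $t_*\in I_0$. We have $|\ddot y|\leq L|y|$ and $\tau<\pi$. By \eqref{sturm} with a suitable $b>L$, the function $|y|/\phi$ is convex in the time $u$. A frontal pair therefore satisfies
\begin{equation}\label{once}
|y(t)|\geq c\,|t-t_*|\qquad\text{for }|t-t_*|\geq Cr .
\end{equation}

Take $c/r$ times of $I_0$, spaced by a large multiple of $r$. Each can serve as $t_*$ with probability at least $cr^d$, and these events are disjoint by \eqref{once}. So a pair is frontal with probability at least $cr^{d-1}$. Conversely, given $Z_i^0$, the probability that $\hat X_j$ ever comes within a distance $r'\leq1$ of $\hat X_i$ is at most $C(r')^{d-1}$.

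The number of frontal pairs thus has mean at least $cN^2r^{d-1}$, which tends to infinity, and variance at most $C(N^2r^{d-1}+N^3r^{2d-2})$. With probability tending to one, it is at least $cN^2r^{d-1}$. Moreover $N^3\ell^{2(d-1)}=N\theta^2\to0$, so we may assume that no characteristic comes within $2\ell$ of two others.

The frontal pairs are then disjoint, and they are contained in $\I$ by \eqref{once}. On $\Omega_N$, each of them evolves alone in the truncated dynamics. Indeed a particle has at most one neighbour, and both follow their characteristics until they first meet.

{\em Step 2: A frontal pair is deflected.} Let $x=\bar X_i-\bar X_j$, $\zeta=x-y$ and $v=\dot y(t_*)$. Then $|\ddot\zeta|\leq L|\zeta|+2|x|^{-\alpha}/N$. Let $A$ be a large constant. By \eqref{once} and a continuity argument, for $t\leq t_*-A\ep$ we have
\[
|\zeta|\leq\frac CN(t_*-t)^{2-\alpha},\qquad|\dot\zeta|\leq\frac CN(t_*-t)^{1-\alpha},
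\]
with $C$ independent of $A$. At time $t_*-A\ep$ this gives
\[
x=-A\ep v+O(\ep A^{2-\alpha})+o(\ep),\qquad\dot x=v+O(A^{1-\alpha})+o(1).
\]
The pair force is central. So on $[t_*-A\ep,t_*+A\ep]$ the angular momentum satisfies $|x\wedge\dot x|\leq C\ep A^{2-\alpha}+o(\ep)$. As $|x|\geq c_1\ep$, the direction of $x$ turns by at most $CA^{3-\alpha}+o(1)$, which is small because $\alpha>3$.

Hence $x\cdot v$ is still negative at time $t_*+A\ep$, and the mean of $\dot x\cdot v$ over this interval is at most $2|v|^2/3$. At some time of the interval we thus have $|\dot x-v|\geq v_0/3$, whereas $\dot y=v+o(1)$. One of the two particles then satisfies $|\bar V-\hat V|\geq v_0/7$, and Proposition \ref{stab} concludes the proof. \qed

\end{document}
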